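# A convergent finite element method for the Ricci flow on piecewise flat three-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite element method for the Ricci flow on a closed manifold of dimension two or three that is known only through the edge lengths of a triangulation. The metric is represented by one symmetric matrix per vertex. A piecewise linear chart of the vertex star transfers this matrix to the adjacent simplices, as the vertex Piola transform does for gradients on embedded surfaces. The resulting tensors are tangentially continuous and have $H^1$-conforming relatives, and the same charts give a weakly consistent curvature. On every time interval on which the flow is smooth, we prove an $\mathcal O(h+\tau)$ error bound in the broken $H^1$ norm, under a step size restriction that allows $\tau=h$. Geodesic distances converge at the same rate up to a factor $|\log h|^{1/2}$. To our knowledge, this is the first convergence proof for a discretization of the Ricci flow on general triangulated three-manifolds.

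**Key words.** Ricci flow; piecewise flat manifold; nonconforming finite element method; Regge metric

**AMS subject classifications.** 65M12, 65M15, 65M60, 53E20

## 1. Introduction

The Ricci flow [17] is a basic tool in the geometry and topology of three-manifolds, and discrete versions of it are used in geometry processing and gravitational physics. We study the numerical solution of

$$\partial_t g=-2\operatorname{Ric}(g)\quad\text{on }M\times(0,T],\qquad g(0)=g_0. \tag{1.1}$$

Here $M$ is a closed connected manifold of dimension $n\in\{2,3\}$, and $g_0$ is a smooth metric. The final time $T$ is any time before the first singularity. As in Regge calculus [24], the algorithm receives only a triangulation of $M$ and the lengths of its edges. It is given no atlas, no embedding and no curvature.

On surfaces, the flow preserves the conformal class and reduces to a scalar equation. This underlies the combinatorial flow of Chow and Luo [5] and the finite element methods of Gawlik [14]. Gao, Gawlik and Li [13] proved convergence of a two-dimensional method built on the parabolic equation for the Gauss curvature.

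No such reduction exists in three dimensions. Miller et al. [23] and Conboye and Miller [7] proposed evolution equations for the edge lengths of a piecewise flat manifold. Fritz [12] discretized the Ricci–DeTurck flow on hypersurfaces of Euclidean space. These methods are supported by computations. The rigorous results in higher dimensions concern the curvature of one fixed metric, which converges as a measure or in negative norms [4, 15, 16]. As far as we know, it has remained open whether any discretization on general triangulated three-manifolds converges to (1.1).

There are two obstacles. The first is geometric. A parabolic system for a tensor calls for $H^1$ tensor fields, but angle defects obstruct the continuity of piecewise polynomial tensors [2]. Moreover, a curvature computed from the edge lengths generally has pointwise errors of order one.

The second obstacle is that (1.1) is only weakly parabolic. DeTurck's modification [9] is strictly parabolic. However, it represents the Ricci flow only while an auxiliary harmonic map heat flow remains a diffeomorphism, and this is guaranteed only for a short time.

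We remove the first obstacle with an idea from surface finite elements. For the surface biharmonic problem, Wu and Zhou [27] store one gradient per vertex and move it to the adjacent faces by the Piola transform of Demlow and Neilan [8]; see [18, 20] for later work on embedded surfaces. One trace is then matched exactly, the remaining mismatch is $\mathcal O(h^2)$, and every discrete function has an $H^1$-conforming relative. Their transform comes from projecting the vertex star onto a plane in $\mathbb R^3$. We replace this projection by a chart computed from the edge lengths, and we transfer metrics instead of gradients. The transitions between the charts also yield a discrete curvature. Vertex frames on triangulated surfaces appear in [19, 22], and discrete connections combined with Whitney forms appear in [6, 22].

For the second obstacle, we treat DeTurck's vector field as a separate unknown. By the Bianchi identity, it satisfies an ordinary differential equation along the Ricci flow. Kotschwar [21] used this cancellation to prove uniqueness, and a similar device is part of the BSSN formulation of the Einstein equations [1]. The scheme therefore approximates (1.1) itself, with no change of gauge.

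In the analysis, first-order accuracy does not bound the gradient of the error pointwise, and the rough discrete curvature creates an initial layer. We handle both by coupling an $H^1$ energy estimate with a time-weighted estimate for the time derivative, of the kind used for nonsmooth data [26]. The outcome is

$$\|g_h^m-g(t_m)\|_{L^2}+\|\partial g_h^m-\nabla g(t_m)\|_{L^2}\lesssim h+\tau\qquad\text{for all }t_m\le T,$$

together with Gromov–Hausdorff convergence of the computed piecewise flat manifolds.

Section 2 contains the reformulation, the mesh assumption and the vertex charts. Section 3 introduces the finite element space, the discrete curvature and the scheme. The error estimates are proved in Section 4.

The notations $X\lesssim Y$ and $X=\mathcal O(Y)$ mean $|X|\le CY$. The constant $C$ may depend on the exact flow on $[0,T]$ and on the constants in Assumption 2.2, but not on $h$, $\tau$ or the time level. The mesh size $h$ is always sufficiently small, and $\tau\le1$.

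## 2. Notation and preliminaries

### 2.1. Differential operators and a parabolic reformulation

Let $\nabla$ be the Levi-Civita connection of $g_0$. Its curvature $\Omega$ is a two-form with values in $\operatorname{End}(TM)$, defined by $[\nabla_k,\nabla_l]X^r=\Omega_{kl}{}^r{}_sX^s$. Norms on $M$ and the $L^2$ pairing $(\cdot,\cdot)_M$ refer to $g_0$. For a metric $g$ with inverse $g^{kl}$, set

$$C_{kij}=\tfrac12(\nabla_ig_{jk}+\nabla_jg_{ik}-\nabla_kg_{ij}),\qquad C^k_{ij}=g^{kl}C_{lij},\qquad W^k=g^{ij}C^k_{ij}.$$

Thus $C^k_{ij}$ is the difference of the connections of $g$ and $g_0$, and $W$ is DeTurck's vector field. Shi's identity [25, Lemma 2.1], with its quadratic terms regrouped, reads

$$-2\operatorname{Ric}(g)_{ij}+(\mathcal L_Wg)_{ij}=g^{kl}\nabla_k\nabla_lg_{ij}+Q_{ij}-\mathcal R(g,\Omega)_{ij}, \tag{2.1}$$

where

$$Q_{ij}=2g^{kl}g^{rs}\big(C_{ikr}C_{jls}-\nabla_kg_{ir}\nabla_lg_{js}\big),\qquad \mathcal R(g,\Omega)_{ij}=g^{kl}\big(g_{ir}\Omega_{jk}{}^r{}_l+g_{jr}\Omega_{ik}{}^r{}_l\big).$$

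For $y=(g,\nabla g,W)$, define

$$B(y)^k_{ij}=(\delta^k_ig_{jl}+\delta^k_jg_{il})W^l,\qquad S(y)_{ij}=Q_{ij}+g^{kr}g^{ls}\nabla_kg_{rs}\nabla_lg_{ij}+2W^kC_{kij}.$$

We also write $(g^{-1}\nabla g)^k_{ij}=g^{kl}\nabla_lg_{ij}$ and $(\sigma:C)^k=\sigma^{ij}C^k_{ij}$.

**Lemma 2.1** (parabolic reformulation). *The solution of (1.1) satisfies, for every Lipschitz symmetric two-tensor $v$,*

$$(\partial_tg,v)_M+(g^{-1}\nabla g-B(y),\nabla v)_M=(S(y)-\mathcal R(g,\Omega),v)_M, \tag{2.2}$$

$$\partial_tW=\partial_t(g^{-1}):C(y),\qquad W(0)=0. \tag{2.3}$$

*Proof.* Insert (2.1) into (1.1), and use

$$(\mathcal L_Wg)_{ij}=\nabla_kB^k_{ij}-2W^kC_{kij},\qquad g^{kl}\nabla_k\nabla_lg=\nabla_k(g^{kl}\nabla_lg)+g^{kr}g^{ls}\nabla_kg_{rs}\nabla_lg.$$

Integration by parts gives (2.2). Next, let $\nabla^g$ be the connection of $g(t)$ and $\operatorname{scal}$ its scalar curvature. The variation formula for the connection and the contracted Bianchi identity give

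$$g^{ij}\partial_tC^k_{ij}=-g^{kl}\big(2g^{ij}\nabla^g_i\operatorname{Ric}_{jl}-\nabla^g_l\operatorname{scal}\big)=0.$$

This proves (2.3), since $C=0$ at $t=0$. ∎

From now on, $B$, $C$ and $S$ are algebraic functions of three independent arguments $y=(g,p,W)$, with $p$ in place of $\nabla g$. They are smooth for positive definite $g$. The function $B$ is linear in $W$ and independent of $p$. The function $C$ is linear in $p$ and independent of $W$, and $S$ is quadratic in $(p,W)$.

### 2.2. Discretization

Let $M_h$ be a simplicial manifold with $n$-simplices $\mathcal T_h$ and vertices $\mathcal V_h$. Each edge $ab$ has a length $\ell_{ab}$, and these lengths make every $K\in\mathcal T_h$ a Euclidean simplex. The simplices are shape-regular and quasi-uniform, with size $h$. We write $\mathcal T_a$ for the simplices containing $a$, $\lambda_a$ for the hat function of $a$, and $x_K$ for the barycenter of $K$.

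On each $K$ we fix Cartesian coordinates, called *flat coordinates*, and $\partial$ denotes the elementwise derivative in these coordinates.

**Assumption 2.2.** There is a homeomorphism $F_h:M_h\to M$ that restricts to a smooth embedding of each closed simplex, such that in flat coordinates

$$|(F_h^*g_0)_{ij}-\delta_{ij}|\lesssim h^2,\qquad|\partial_k(F_h^*g_0)_{ij}|\lesssim h. \tag{2.4}$$

**Remark 2.3** (admissible meshes). If the $\ell_{ab}$ are geodesic distances, then (2.4) holds for the barycentric maps of [10, 11]. Suitable triangulations of any closed manifold exist for all small $h$ [3]. Multiplying the lengths by arbitrary factors $1+\mathcal O(h^2)$ preserves (2.4). No symmetry or angle condition is imposed, and the algorithm never uses $F_h$.

We identify $M_h$ with $M$ through $F_h$. The coordinate vectors of $K$ then form a basis of $T_xM$ at every $x\in K$. On $K$, tensors are identified with their components in this basis. A volume comparison shows that the cardinality of $\mathcal T_a$ is uniformly bounded.

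Let $\Gamma=(\Gamma^r_{ks}\,dx^k)$ be the matrix of connection forms of $g_0$ in flat coordinates. By (2.4),

$$|\Gamma|\lesssim h,\qquad \partial w=\nabla w+\mathcal O(h|w|)\quad\text{for every smooth tensor }w\text{ on }K. \tag{2.5}$$

For a tensor $w$ at a vertex $a$, let $\mathcal P_aw$ be its extension by parallel transport along the geodesics from $a$. At distance $\mathcal O(h)$ from $a$, the standard estimate for such fields and (2.5) give

$$|\nabla\mathcal P_aw|\lesssim h|w|,\qquad \mathcal P_aw=w+\mathcal O(h^2|w|)\quad\text{on each }K\in\mathcal T_a. \tag{2.6}$$

We denote by $(\cdot,\cdot)_h$ and $\|\cdot\|$ the $L^2$ pairing and norm computed in flat coordinates. Their integrands differ from those on $M$ by relative errors $\mathcal O(h^2)$. We also set $\|v\|_1^2=\|v\|^2+\|\partial v\|^2$, write $\|\cdot\|_\infty$ for the maximum norm, and let $\bar v$ be the elementwise mean of $v$.

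### 2.3. Vertex charts

Fix $a\in\mathcal V_h$ and $K_a\in\mathcal T_a$. Call two simplices of $\mathcal T_a$ adjacent if they share a facet, and choose a spanning tree of this connected graph.

Place $K_a$ isometrically in $\mathbb R^n$ with $a$ at the origin. Then unfold the other simplices along the tree, each on the opposite side of the facet shared with its parent. This gives isometries $\iota_K:K\to\mathbb R^n$ for $K\in\mathcal T_a$. In general they do not fit together.

For each neighbor $b$ of $a$, choose one simplex $K(b)$ containing the edge $ab$. The *vertex chart* $\chi_a$ is the continuous piecewise affine map on the star of $a$ with

$$\chi_a(a)=0,\qquad\chi_a(b)=\iota_{K(b)}(b).$$

Its derivative on $K$ is a constant matrix $J_a^K$. The construction uses only the edge lengths, and $|\chi_a(b)|=\ell_{ab}$.

**Lemma 2.4** ($\mathcal O(h^2)$ approximation of the vertex charts). *For each vertex $a$ there is a linear map $L_a:T_aM\to\mathbb R^n$ with $L_a^*\delta=g_0(a)+\mathcal O(h^2)$ such that, as maps on $T_aM$,*

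$$J_a^K=L_a(I+\eta_a^K),\qquad|\eta_a^K|\lesssim h^2\qquad\forall K\in\mathcal T_a. \tag{2.7}$$

*Proof.* Regard each $d\iota_K$ as a map on $T_aM$, and put $L_a=d\iota_{K_a}$. By (2.4), every $d\iota_K$ is an isometry up to $\mathcal O(h^2)$.

Let $K$ and $K'$ be adjacent in the tree, with common facet $F$. The maps $d\iota_K$ and $d\iota_{K'}$ agree on $T_aF$. The two simplices lie on opposite sides of $F$, both in $M$ and after unfolding. Hence $d\iota_{K'}(d\iota_K)^{-1}$ fixes a hyperplane pointwise, preserves its sides, and is orthogonal up to $\mathcal O(h^2)$.

The image of a unit normal $\nu$ of this hyperplane therefore has tangential part $\mathcal O(h^2)$, length $1+\mathcal O(h^2)$, and a positive component along $\nu$. So it equals $\nu+\mathcal O(h^2)$, and $d\iota_{K'}=d\iota_K+\mathcal O(h^2)$. The tree has bounded size, so $d\iota_K=L_a+\mathcal O(h^2)$ for all $K\in\mathcal T_a$.

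Let $\xi_{ab}\in T_aM$ be the initial velocity of the edge $ab$, parametrized affinely over $[0,1]$. It does not depend on the simplex containing the edge. For every such simplex $K$,

$$J_a^K\xi_{ab}=\chi_a(b)=d\iota_{K(b)}\xi_{ab}=L_a\xi_{ab}+\mathcal O(h^3).$$

The $n$ vectors $h^{-1}\xi_{ab}$ belonging to $K$ form a uniformly conditioned basis, and (2.7) follows. ∎

**Remark 2.5** (relation to the Piola transform). On a polyhedral surface in $\mathbb R^3$, one can take for $\chi_a$ the orthogonal projection onto the plane of $K_a$. The Piola pullback of vectors by this chart is the vertex transform of [8, 27], which matches conormal components. We use the covariant pullback, which matches tangential components.

## 3. Finite element method on piecewise flat manifolds

### 3.1. The tensor space

Let $\mathbb S$ be the space of symmetric $n\times n$ matrices. Define

$$V_h:=\Big\{v:\ v|_K=\sum_{a\in K}\lambda_a\,(J_a^K)^\top v_a\,J_a^K\ \ \forall K\in\mathcal T_h,\quad v_a\in\mathbb S\Big\}. \tag{3.1}$$

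In other words, $v=\sum_a\lambda_a\chi_a^*v_a$. Since $\lambda_a$ and $\chi_a$ are continuous, the restriction of $v$ to the tangent space of any subsimplex is single-valued. A positive definite element of $V_h$ is therefore a Regge metric. In particular, it assigns to each edge the length $\ell_{ab}(v)$ given by

$$\ell_{ab}(v)^2=\tfrac12\big(\chi_a(b)^\top v_a\,\chi_a(b)+\chi_b(a)^\top v_b\,\chi_b(a)\big). \tag{3.2}$$

This is the value of $v$ on the edge vector at the midpoint.

The other components of $v$ may jump. Following [27], we compare $v$ with an *$H^1$-conforming relative*, the Lipschitz tensor field

$$\Pi_h^cv:=\sum_{a\in\mathcal V_h}\lambda_a\,\mathcal P_a(L_a^*v_a).$$

**Lemma 3.1** ($H^1$-conforming relative). *For $v\in V_h$, $K\in\mathcal T_h$ and $1\le q\le\infty$,*

$$\|v-\Pi_h^cv\|_{L^q(K)}+h\|\partial v-\nabla\Pi_h^cv\|_{L^q(K)}\lesssim h^2\|v\|_{L^q(K)}. \tag{3.3}$$

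*Consequently,*

$$\|\Pi_h^cv\|_{H^1(M)}\lesssim\|v\|_1,\qquad\|v\|_\infty\lesssim h^{-1/2}\|v\|_1. \tag{3.4}$$

*Proof.* By (2.6) and (2.7), on $K$ we have

$$\chi_a^*v_a-\mathcal P_a(L_a^*v_a)=\mathcal O(h^2|v_a|),\qquad \nabla\mathcal P_a(L_a^*v_a)=\mathcal O(h|v_a|).$$

Since $\partial(\chi_a^*v_a)=0$, $|d\lambda_a|\lesssim h^{-1}$ and $|v_a|\lesssim h^{-n/q}\|v\|_{L^q(K)}$, this proves (3.3) and the first part of (3.4). An inverse inequality, (3.3) with $q=6$, and the Sobolev embedding on $M$ give

$$\|v\|_\infty\lesssim h^{-n/6}\|v\|_{L^6}\lesssim h^{-1/2}\|\Pi_h^cv\|_{L^6(M)}\lesssim h^{-1/2}\|v\|_1.\qquad∎$$

### 3.2. Approximation properties

For a smooth symmetric two-tensor $w$, let $I_hw\in V_h$ have the nodal matrices $(L_a^{-1})^*w(a)$.

**Lemma 3.2** (approximation). *It holds that*

$$\|I_hw-w\|_\infty+h\|\partial I_hw-\nabla w\|_\infty\lesssim h^2\|w\|_{C^2(M)}. \tag{3.5}$$

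*Proof.* Let $\|w\|_{C^2(M)}=1$. Applying (2.5) to $w$ and to $\nabla w$ gives $\partial w=\nabla w(x_K)+\mathcal O(h)$ on $K$. Hence

$$w(x)=w(x_K)+\nabla w(x_K)(x-x_K)+\mathcal O(h^2).$$

By (2.7), the vertex values of the affine function $I_hw|_K$ equal those of $w$ up to $\mathcal O(h^2)$. Both bounds follow. ∎

We now define the discrete curvature. Order the vertices. For each edge $ab$ with $a<b$, choose one simplex $K_{ab}$ containing it, and set

$$U_{ab}:=J_a^{K_{ab}}(J_b^{K_{ab}})^{-1},\qquad X_{ab}^K:=(J_a^K)^{-1}U_{ab}J_b^K-I\quad\text{for every }K\supset ab.$$

The matrix $U_{ab}$ is the transition from the chart at $b$ to the chart at $a$. With the Whitney forms $w_{ab}=\lambda_ad\lambda_b-\lambda_bd\lambda_a$, let

$$\Omega_h|_K:=\sum_{a<b,\ ab\subset K}X_{ab}^K\,dw_{ab}. \tag{3.6}$$

This is a piecewise constant, matrix-valued two-form.

**Lemma 3.3** (weak consistency of the curvature). *We have $\|\Omega_h\|_\infty\lesssim1$. For every Lipschitz two-form $\Phi$ with values in $\operatorname{End}(TM)$,*

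$$|(\Omega_h-\Omega,\Phi)_M|\lesssim h\|\Phi\|_{W^{1,1}(M)}. \tag{3.7}$$

*Proof.* Let $P_{ab}:T_bM\to T_aM$ be the parallel transport of $g_0$ along the edge. In the flat coordinates of any simplex containing the edge, (2.5) gives

$$P_{ab}=I+\int_a^b\Gamma+\mathcal O(h^4)=I+\mathcal O(h^2).$$

Applying (2.7) on $K_{ab}$, we obtain

$$U_{ab}=L_a(I+\varepsilon_{ab})P_{ab}L_b^{-1},\qquad\varepsilon_{ab}\in\operatorname{End}(T_aM),\quad|\varepsilon_{ab}|\lesssim h^2.$$

The endomorphism $\varepsilon_{ab}$ depends only on the edge. Applying (2.7) on an arbitrary $K\supset ab$ now gives

$$I+X_{ab}^K=(I+\eta_a^K)^{-1}(I+\varepsilon_{ab})P_{ab}(I+\eta_b^K),$$

and therefore

$$X_{ab}^K=(\eta_b^K-\eta_a^K)+\int_a^b\Gamma+\varepsilon_{ab}+\mathcal O(h^4). \tag{3.8}$$

Since $|dw_{ab}|\lesssim h^{-2}$, the form $\Omega_h$ is bounded, and the remainder in (3.8) contributes $\mathcal O(h^2)$ to (3.6). We examine the other three terms.

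The first term contributes nothing, because $\sum_{a<b}(\eta_b^K-\eta_a^K)w_{ab}=d\sum_a\eta_a^K\lambda_a$ is closed.

For the second term, the form $\sum_{a<b}(\int_a^b\Gamma)w_{ab}$ has the same edge integrals as $\Gamma$. By Stokes' theorem, its exterior derivative is a constant two-form with the same integrals as $d\Gamma$ over the triangles of $K$. By (2.5),

$$d\Gamma=\Omega-\Gamma\wedge\Gamma=\Omega(x_K)+\mathcal O(h).$$

Shape regularity then shows that the second term contributes $\Omega+\mathcal O(h)$.

For the third term, define the global one-form

$$\varepsilon_h:=\sum_{a<b}w_{ab}\otimes\mathcal P_a\varepsilon_{ab},\qquad\|\varepsilon_h\|_\infty\lesssim h.$$

It is tangentially continuous, so its elementwise covariant exterior derivative $d^\nabla\varepsilon_h$ is also the distributional one. By (2.6), $d^\nabla\varepsilon_h=\sum_{a<b}\varepsilon_{ab}\,dw_{ab}+\mathcal O(h^2)$ on $K$.

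Altogether, $\Omega_h=\Omega+d^\nabla\varepsilon_h+\mathcal O(h)$. Integration by parts gives $|(d^\nabla\varepsilon_h,\Phi)_M|\lesssim h\|\nabla\Phi\|_{L^1(M)}$, which proves (3.7). ∎

### 3.3. Linearly implicit FEM

Let $\tau=T/N$, $t_m=m\tau$ and $Dv^m=(v^m-v^{m-1})/\tau$. The unknowns are $g_h^m\in V_h$ and a piecewise constant vector field $W_h^m$. Write

$$y_h^m=(\bar g_h^m,\partial g_h^m,W_h^m),\qquad A^m=(\bar g_h^m)^{-1}.$$

Initially, $W_h^0=0$ and every nodal matrix of $g_h^0$ is the identity. By (3.2), $g_h^0$ has exactly the given edge lengths.

For $m=1,\dots,N$, find $g_h^m\in V_h$ such that, for all $v\in V_h$,

$$(Dg_h^m,v)_h+\big(A^{m-1}\partial g_h^m-B(y_h^{m-1}),\partial v\big)_h=\big(S(y_h^{m-1})-\mathcal R(\bar g_h^{m-1},\Omega_h),v\big)_h. \tag{3.9}$$

Then update, on each simplex,

$$W_h^m=W_h^{m-1}+(A^m-A^{m-1}):C(y_h^{m-1}). \tag{3.10}$$

If $\bar g_h^{m-1}$ is positive definite, then (3.9) is a symmetric positive definite linear system with $n(n+1)/2$ unknowns per vertex. All its coefficients are piecewise constant. The scheme contains no penalty term and no tunable parameter.

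## 4. Error estimates

Let $g_*(t)=I_hg(t)$, and let $W_*(t)$ be the piecewise constant field with value $W(x_K,t)$ on $K$. Put $y_*=(\bar g_*,\partial g_*,W_*)$ and $A_*=\bar g_*^{-1}$. Since $I_h$ commutes with $\partial_t$, Lemma 3.2 gives

$$\|\partial_t^j(g_*-g)\|_\infty+\|\partial_t^j(y_*-y)\|_\infty\lesssim h,\qquad j=0,1,2,3. \tag{4.1}$$

The errors are

$$e^m=g_h^m-g_*(t_m),\qquad\zeta^m=W_h^m-W_*(t_m),\qquad z^m=y_h^m-y_*(t_m)=(\bar e^m,\partial e^m,\zeta^m).$$

We measure them by the nondecreasing quantity

$$Y_m:=\max_{0\le j\le m}\big(\|e^j\|_1^2+\|\zeta^j\|^2\big)+\tau\sum_{j=1}^m\|De^j\|^2.$$

By Lemma 2.4, the nodal matrices of $e^0$ are $\mathcal O(h^2)$. Since $\zeta^0=0$, it follows that $Y_0\lesssim h^2$.

Fix $c_*\in(0,1]$ such that the eigenvalues of $\bar g_*(t)+e$ lie in a fixed compact subset of $(0,\infty)$ whenever $|e|\le c_*$. We say that level $m$ is *admissible* if the discrete solution exists up to level $m$ and $\|e^j\|_\infty\le c_*$ for all $j\le m$.

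### 4.1. Some auxiliary lemmas

Define the residuals

$$\begin{aligned}R^m(v)={}&(Dg_*^m,v)_h+\big(A_*^{m-1}\partial g_*^m-B(y_*^{m-1}),\partial v\big)_h-\big(S(y_*^{m-1})-\mathcal R(\bar g_*^{m-1},\Omega_h),v\big)_h,\\ r^m={}&DW_*^m-DA_*^m:C(y_*^{m-1}).\end{aligned}$$

**Lemma 4.1** (consistency). *For all $v\in V_h$,*

$$|R^m(v)|\lesssim(h+\tau)\|v\|_1,\qquad|DR^m(v)|\lesssim(h+\tau)\|v\|_1,\qquad\|r^m\|_\infty\lesssim h+\tau,$$

*where $m\ge2$ in the second bound.*

*Proof.* The last bound follows from (2.3), (4.1) and Taylor's formula.

For $t\in[\tau,T]$, define $R(t)$ by replacing $t_m$ and $t_{m-1}$ in $R^m$ with $t$ and $t-\tau$. Since $DR^m$ is an average of $\partial_tR$, it suffices to bound $R(t)(v)$ and $\partial_tR(t)(v)$. Subtract (2.2) tested with $v^c=\Pi_h^cv$, which does not depend on $t$. Three kinds of terms remain.

1. Differences between discrete and exact coefficients, with $\Omega_h$ kept fixed, are paired with $v$ or $\partial v$. By (4.1) and the boundedness of $\Omega_h$, these differences and their time derivatives are $\mathcal O(h+\tau)$ pointwise.

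2. Bounded coefficients with bounded time derivatives are paired with $v-v^c$ or $\partial v-\nabla v^c$, or enter the difference between $(\cdot,\cdot)_h$ and $(\cdot,\cdot)_M$. By (3.3) and (2.4), these terms are $\mathcal O(h\|v\|_1)$.

3. The last term is $(\mathcal R(g,\Omega_h-\Omega),v^c)_M=(\Omega_h-\Omega,\Phi(t))_M$. Here $\Phi(t)$ is linear in $v^c$, with coefficients that are smooth on $M\times[0,T]$. By (3.7) and (3.4), this term and its time derivative are $\mathcal O(h\|v\|_1)$. ∎

Subtracting $R^m$ from (3.9) gives the error equation

$$(De^m,v)_h+(A^{m-1}\partial e^m+G^{m-1},\partial v)_h=(f^{m-1},v)_h-R^m(v), \tag{4.2}$$

where, for $0\le j<N$,

$$\begin{aligned}G^j&=(A^j-A_*^j)\partial g_*^{j+1}-B(y_h^j)+B(y_*^j),\\ f^j&=S(y_h^j)-S(y_*^j)-\mathcal R(\bar g_h^j,\Omega_h)+\mathcal R(\bar g_*^j,\Omega_h).\end{aligned}$$

For $j\ge1$, introduce the piecewise constant functions

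$$Z^j=|z^j|+|z^{j-1}|,\qquad H^j=(1+Z^j)|D\bar e^j|+Z^j+h+\tau.$$

**Lemma 4.2** (nonlinear terms). *If level $j$ is admissible, then the following pointwise bounds hold whenever their terms are defined:*

$$|G^j|\lesssim|\bar e^j|+|\zeta^j|,\qquad|f^j|\lesssim|z^j|+|z^j|^2, \tag{4.3}$$

$$|D\zeta^j|\lesssim(1+|z^{j-1}|)|D\bar e^j|+|z^{j-1}|+h+\tau\le H^j, \tag{4.4}$$

$$|DA^j|Z^j+|DG^j|\lesssim H^j,\qquad|Df^j|\lesssim(1+Z^j)\big(|\partial De^j|+H^j\big). \tag{4.5}$$

*Proof.* On each simplex, $G^j=G(t_j,z^j)$ and $f^j=f(t_j,z^j)$, where $G$ and $f$ vanish at $z=0$. Let $z=(e,p,\zeta)$ with $|e|\le c_*$, and let $z'=(e',p',\zeta')$ be an increment. The structure of $B$ and $S$ described after Lemma 2.1 and the boundedness of $\Omega_h$ give

$$\begin{aligned}|G|+|\partial_tG|&\lesssim|e|+|\zeta|,&|\partial_zG\,z'|&\lesssim(1+|z|)|e'|+|\zeta'|,\\ |f|+|\partial_tf|&\lesssim|z|+|z|^2,&|\partial_zf\,z'|&\lesssim(1+|z|)^2|e'|+(1+|z|)(|p'|+|\zeta'|).\end{aligned}$$

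This contains (4.3). Similarly,

$$|D(A^j-A_*^j)|\lesssim|D\bar e^j|+|\bar e^{j-1}|,\qquad|DA^j|\lesssim1+|D\bar e^j|.$$

By (3.10),

$$D\zeta^j=D(A^j-A_*^j):C(y_h^{j-1})+DA_*^j:\big(C(y_h^{j-1})-C(y_*^{j-1})\big)-r^j.$$

Since $|C(y_h^{j-1})-C(y_*^{j-1})|\lesssim|z^{j-1}|$ and $|\bar e^{j-1}|\le1$, we obtain (4.4). Finally, integrate the derivative bounds for $G$ and $f$ along the segment from $(t_{j-1},z^{j-1})$ to $(t_j,z^j)$. Inserting (4.4) gives (4.5). ∎

We shall use twice that

$$\|Z^j\|\lesssim Y_j^{1/2},\qquad\|H^j\|\lesssim\|De^j\|+(1+\|De^j\|_\infty)Y_j^{1/2}+h+\tau. \tag{4.6}$$

**Lemma 4.3** (one time step). *There is $c_1\in(0,1]$ with the following property. If level $m-1$ is admissible and $h^{-1/2}(Y_{m-1}^{1/2}+h+\tau)\le c_1$, then level $m$ is uniquely defined and admissible, and*

$$Y_m\lesssim Y_{m-1}+(h+\tau)^2.$$

*Proof.* The coefficient $A^{m-1}$ is uniformly positive definite, so (3.9) has a unique solution. Put $\rho=Y_{m-1}^{1/2}+h+\tau$, and test (4.2) with $v=e^m-e^{m-1}$. By (4.3), Lemma 4.1 and (3.4),

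$$\tau^{-1}\|v\|^2+\|\partial v\|^2\lesssim\rho\|v\|_1+Y_{m-1}\|v\|_\infty\lesssim\rho\|v\|_1.$$

Hence $\|v\|_1^2+\tau\|De^m\|^2\lesssim\rho^2$. It follows that $\|e^m\|_\infty\lesssim h^{-1/2}\rho$, which is at most $c_*$ if $c_1$ is small. Thus $W_h^m$ is defined, and (4.4) gives

$$\|\zeta^m-\zeta^{m-1}\|\lesssim\|v\|+\|v\|_\infty Y_{m-1}^{1/2}+\tau\rho\lesssim\rho.\qquad∎$$

The next lemma controls the time derivative in the maximum norm. The weight $t_j$ accounts for the initial layer.

**Lemma 4.4** (weighted estimate of the time derivative). *There is $c_2\in(0,1]$ such that, if level $m\ge1$ is admissible and $\vartheta:=h^{-1/2}Y_m^{1/2}\le c_2$, then*

$$t_m\|De^m\|^2+\tau\sum_{j=1}^m(t_j+h^2)\|De^j\|_1^2\lesssim Y_m+(h+\tau)^2, \tag{4.7}$$

$$\tau\sum_{j=1}^m\|De^j\|_\infty\lesssim h^{-1/2}|\log h|^{1/2}\big(Y_m^{1/2}+h+\tau\big). \tag{4.8}$$

*Proof.* Write $u^j=De^j$ and $\rho=Y_m^{1/2}+h+\tau$. For $2\le j\le m$, the difference quotient of (4.2) is

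$$(Du^j,v)_h+(A^{j-1}\partial u^j,\partial v)_h=-\big(DA^{j-1}\partial e^{j-1}+DG^{j-1},\partial v\big)_h+(Df^{j-1},v)_h-DR^j(v).$$

By (4.6) and (3.4),

$$\|H^{j-1}\|\lesssim\|u^{j-1}\|+\vartheta\|u^{j-1}\|_1+\rho,\qquad\|(1+Z^{j-1})v\|\lesssim\|v\|+\vartheta\|v\|_1.$$

Together with (4.5) and Lemma 4.1, this bounds the right-hand side by a constant times

$$\big(\|u^{j-1}\|+\vartheta\|u^{j-1}\|_1+\rho\big)\|v\|_1+\|u^{j-1}\|_1\|v\|.$$

Let $\alpha>0$ be a uniform lower bound for the eigenvalues of $A^{j-1}$. Take $v=u^j$ and apply Young's inequality. For small $c_2$, we obtain

$$D\|u^j\|^2+\alpha\|u^j\|_1^2\le\frac\alpha4\|u^{j-1}\|_1^2+C\big(\|u^j\|^2+\|u^{j-1}\|^2+\rho^2\big).$$

Multiply by $\tau t_{j-1}$ and sum over $j=2,\dots,m$. We have $t_{j-1}\ge t_j/2$ and

$$\tau t_{j-1}D\|u^j\|^2=t_j\|u^j\|^2-t_{j-1}\|u^{j-1}\|^2-\tau\|u^j\|^2.$$

Since $\tau\sum_{j\le m}\|u^j\|^2\le Y_m$, it follows that

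$$t_m\|u^m\|^2+\frac\alpha4\tau\sum_{j=2}^mt_j\|u^j\|_1^2\le\frac\alpha4\tau^2\|u^1\|_1^2+C\rho^2.$$

Now $\tau^2\|u^1\|_1^2=\|e^1-e^0\|_1^2\le4Y_m$, and $h^2\|u^j\|_1^2\lesssim\|u^j\|^2$ by an inverse inequality. This proves (4.7).

Estimate (4.8) follows from (3.4), (4.7), the Cauchy–Schwarz inequality and $\tau\sum_j(t_j+h^2)^{-1}\lesssim|\log h|$. ∎

**Lemma 4.5** (energy estimate). *If level $m$ is admissible, then*

$$Y_m\lesssim(h+\tau)^2+\tau\sum_{j=1}^mY_j+Y_m\,\tau\sum_{j=1}^m\|De^j\|_\infty. \tag{4.9}$$

*Proof.* Set

$$\Sigma:=\tau\sum_{j=1}^m\big(\|De^j\|+\|H^j\|\big)Y_j^{1/2}.$$

The inequality $D\|v^j\|^2\le2\|Dv^j\|\,\|v^j\|$ and (4.4) give

$$\|e^i\|^2+\|\zeta^i\|^2\lesssim h^2+\Sigma,\qquad0\le i\le m. \tag{4.10}$$

Let $a_j=(A^j\partial e^j,\partial e^j)_h$. Since $A^{j-1}$ is symmetric and positive definite,

$$(A^{j-1}\partial e^j,\partial De^j)_h\ge\tfrac12Da_j-\tfrac12(DA^j\partial e^j,\partial e^j)_h.$$

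Test (4.2) at level $j$ with $v=\tau De^j$, and sum over $j=1,\dots,i$, where $1\le i\le m$. Summation by parts in the terms containing $G$ and $R$ yields

$$\begin{aligned}\tfrac12a_i+\tau\sum_{j=1}^i\|De^j\|^2\le{}&\tfrac12a_0+\tau\sum_{j=1}^i\Big[\tfrac12(DA^j\partial e^j,\partial e^j)_h+(f^{j-1},De^j)_h\Big]\\&-(G^{i-1},\partial e^i)_h+(G^0,\partial e^0)_h+\tau\sum_{j=1}^{i-1}(DG^j,\partial e^j)_h\\&-R^i(e^i)+R^1(e^0)+\tau\sum_{j=1}^{i-1}(DR^{j+1})(e^j).\end{aligned}$$

The function $f^{j-1}$ is piecewise constant, so $De^j$ may be replaced by $D\bar e^j$ in its pairing. By (4.3) and (4.5), each summand containing $DA$, $f$ or $DG$ is then bounded by $C\|H^j\|\,\|Z^j\|$. The corresponding sums are therefore $\mathcal O(\Sigma)$.

The last line is $\mathcal O((h+\tau)Y_m^{1/2})$ by Lemma 4.1, and the initial terms are $\mathcal O(h^2)$. By (4.3) and (4.10),

$$|(G^{i-1},\partial e^i)_h|\le\tfrac14a_i+C(h^2+\Sigma).$$

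Adding (4.10) and taking the maximum over $i$, we find

$$Y_m\lesssim h^2+(h+\tau)Y_m^{1/2}+\Sigma.$$

By (4.6) and Young's inequality, for every $\epsilon>0$,

$$\Sigma\le\epsilon Y_m+C_\epsilon\Big((h+\tau)^2+\tau\sum_{j=1}^mY_j\Big)+CY_m\,\tau\sum_{j=1}^m\|De^j\|_\infty.$$

A small choice of $\epsilon$ gives (4.9). ∎

### 4.2. Broken $H^1$ norm error estimate

**Theorem 4.6** (broken $H^1$ norm error estimate). *Let $g$ be a smooth solution of (1.1) on $M\times[0,T]$, with $n\in\{2,3\}$, and let Assumption 2.2 hold. There are $h_0,c_0>0$ such that, if*

$$h\le h_0,\qquad\tau\le c_0\,h^{1/2}|\log h|^{-1/2}, \tag{4.11}$$

*then (3.9)–(3.10) has a unique solution and every $g_h^m$ is positive definite. Moreover, for $0\le m\le N$,*

$$\|g_h^m-g(t_m)\|+\|\partial g_h^m-\nabla g(t_m)\|+\|W_h^m-W(t_m)\|\lesssim h+\tau, \tag{4.12}$$

$$\|g_h^m-g(t_m)\|_\infty\lesssim h^{-1/2}(h+\tau). \tag{4.13}$$

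*For $m\ge1$, the Ricci tensor is approximated with*

$$\big\|-\tfrac12Dg_h^m-\operatorname{Ric}(g(t_m))\big\|\lesssim t_m^{-1/2}(h+\tau). \tag{4.14}$$

*Proof.* Put $\kappa=h^{-1/2}|\log h|^{1/2}(h+\tau)$. Under (4.11), we can make $\kappa$ and $\tau$ as small as we wish by choosing $h_0$ and $c_0$.

We show by induction that level $m$ is admissible and

$$Y_m\le\Lambda^2(h+\tau)^2, \tag{4.15}$$

where $\Lambda\ge1$ is fixed below. For $m=0$, this holds once $\Lambda$ is large, since $Y_0\lesssim h^2$.

Suppose that the claim holds up to level $m-1$ and that $\Lambda\kappa$ is small. By Lemma 4.3, level $m$ is admissible and $Y_m\lesssim\Lambda^2(h+\tau)^2$. Lemma 4.4 therefore applies and gives

$$\tau\sum_{j=1}^m\|De^j\|_\infty\lesssim\Lambda\kappa.$$

We can thus absorb the last term of (4.9), together with the term $\tau Y_m$. The same argument applies at all earlier levels. Hence

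$$Y_i\le C_1(h+\tau)^2+C_1\tau\sum_{j<i}Y_j,\qquad0\le i\le m,$$

with a constant $C_1\ge1$ that does not depend on $\Lambda$. The discrete Gronwall inequality gives $Y_m\le C_1e^{C_1T}(h+\tau)^2$. Choose $\Lambda^2=C_1e^{C_1T}$, and then choose $h_0$ and $c_0$ so that $\Lambda\kappa$ and $\tau$ are small enough. This closes the induction.

Estimates (4.12) and (4.13) follow from (4.15), (4.1) and (3.4). The right-hand side of (4.13) is $\mathcal O(\kappa)$, which gives positive definiteness. Finally, (4.14) follows from (4.7), since

$$Dg_*^m=-2\operatorname{Ric}(g(t_m))+\mathcal O(h+\tau).\qquad∎$$

### 4.3. Distance error estimate

The lengths $\ell_{ab}(g_h^m)$ from (3.2) turn the scheme into an evolution of piecewise flat manifolds. Their distance functions converge faster than (4.13) alone would show.

**Theorem 4.7** (distance error estimate). *Under the hypotheses of Theorem 4.6, with $h_0$ and $c_0$ reduced if necessary, the lengths $\ell_{ab}(g_h^m)$ define a nondegenerate piecewise flat metric $\hat g_h^m$ on $M_h$. Its distance function $d_h^m$ satisfies*

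$$\max_{0\le m\le N}\ \sup_{x,x'\in M}\big|d_h^m(x,x')-d_{g(t_m)}(x,x')\big|\lesssim|\log h|^{1/2}(h+\tau). \tag{4.16}$$

*In particular, the same bound holds for the Gromov–Hausdorff distance between $(M_h,\hat g_h^m)$ and $(M,g(t_m))$.*

*Proof.* On $K$, the tensor $\hat g_h^m$ is constant. It agrees with $g_h^m$ on each edge vector at the midpoint of that edge. Shape regularity and (3.5) give

$$\|\hat g_h^m-g(t_m)\|_{L^\infty(K)}\lesssim\|e^m\|_{L^\infty(K)}+h. \tag{4.17}$$

The right-hand side is $\mathcal O(\kappa)$. Hence $\hat g_h^m$ is positive definite and uniformly equivalent to $g_0$.

Let $\gamma$ be a shortest curve from $x$ to $x'$ for either $\hat g_h^m$ or $g(t_m)$, and let $\mu$ be its $g_0$-length measure. It suffices to show that the lengths of $\gamma$ in the two metrics differ by at most the right-hand side of (4.16).

The part of $\gamma$ between its first and last visits to a closed ball $B_r$ is itself shortest. Therefore $\mu(B_r)\lesssim r$. Define the density

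$$\varrho=\sum_{K\in\mathcal T_h}\frac{\mu(K)}{|K|}\mathbf 1_K.$$

It satisfies

$$\varrho\lesssim h^{1-n},\qquad\int_M\varrho\lesssim1,\qquad\int_{B_r}\varrho\lesssim r\quad\text{for }r\ge h.$$

By (4.17), an inverse inequality and (3.3), the difference of the two lengths is bounded by a constant times

$$\sum_K\mu(K)\big(\|e^m\|_{L^\infty(K)}+h\big)\lesssim h+\int_M\varrho\,|\Pi_h^ce^m|\lesssim h+\|\varrho\|_{H^{-1}(M)}\|e^m\|_1. \tag{4.18}$$

For $n\le3$, the Green function of $1-\Delta_{g_0}$ is bounded by $C/d_{g_0}(x,x')$. Splitting $M$ into a ball of radius $h$ and dyadic annuli, we obtain

$$\sup_{x\in M}\int_M\frac{\varrho(x')}{d_{g_0}(x,x')}\,dx'\lesssim|\log h|.$$

Hence $\|\varrho\|_{H^{-1}(M)}^2\lesssim|\log h|$. Combining this with (4.18) and (4.15) proves (4.16). ∎

**Remark 4.8** (scope). For $\tau=h$, Theorem 4.6 gives first order in the broken $H^1$ norm, which is the approximation order of piecewise affine tensors. The constants depend on the smooth flow on $[0,T]$, and nothing is claimed at or beyond a singular time. The restriction $n\le3$ enters the stability proof through the second inequality in (3.4), so higher dimensions are not covered. The scheme evolves the nodal matrices and $W_h$ rather than the edge lengths alone, and the results do not decide the convergence of the flows in [7, 23].
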